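\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mytheorem}{Theorem}[subsection]
\newtheorem{corollary}[mytheorem]{Corollary}
\newtheorem{lemma}[mytheorem]{Lemma}
\newtheorem{proposition}[mytheorem]{Proposition}

\def\AA{{\mathbb A}}
\def\FF{{\mathbb F}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\coh}{H}
\newcommand{\rcoh}{\widetilde{\operatorname{H}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gal}{Gal}
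\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title[Infinite unramified cohomology]{Infinite unramified cohomology over the algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct a smooth projective variety over $\overline{\FF}_p$ whose third unramified cohomology group is infinite, and whose $p$-adic cycle class map in codimension two has the additive group of $\overline{\FF}_p$ as its cokernel.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper gives a negative answer to the finiteness problem for unramified cohomology of degree three over the algebraic closure of a finite field. Let $p$ be any prime, including $2$, and put $k:=\overline{\FF}_p$. For a smooth projective variety $X$, the group $\coh^3_{\nr}(X,\QQ/\ZZ(2))$, taken with its $p$-primary part as in \cite{CTK}, is a birational invariant which controls the integral Tate conjecture in codimension two. Over a finite field it is expected to be finite \cite{CTK}. Over $\overline{\QQ}$ it can be infinite, by work of Schoen \cite{Sc}. For varieties over $k$, neither finiteness nor an infinite example seems to have been known.

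Let $S$ be a supersingular K3 surface over $k$, that is, one of Picard number $22$. Its Brauer group $\Br(S)$ is isomorphic to the additive group of $k$. Here is the main result.

\begin{theorem}\label{t:main}
There is a smooth projective variety $Y$ over $k$, of dimension $2p+1$, such that for $X:=S\times Y$ we have an injection
\begin{equation}\label{e:inj}
\Br(S)\hookrightarrow \coh^3_{\nr}(X,\QQ/\ZZ(2))
\end{equation}
and an exact sequence
\begin{equation}\label{e:coker}
\CH^2(X)\otimes\ZZ_p\overset{\cl}{\lra} \coh^4(X,\ZZ_p(2))\lra \Br(S)\lra 0.
\end{equation}
In particular $\coh^3_{\nr}(X,\QQ/\ZZ(2))$ has infinite $p$-torsion, and the $p$-adic integral Tate conjecture fails for $X$ with an infinite cokernel.
\end{theorem}

The injection \eqref{e:inj} is constructed in Theorem \ref{t:unram}, and \eqref{e:coker} is Theorem \ref{t:coker}. No infinite torsion cokernel can occur at a prime $\ell\neq p$, where cohomology is finitely generated. For our $X$, the $\ell$-adic cycle class map in codimension two is in fact surjective for all $\ell\ne p$ (Proposition \ref{p:ell}).

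\subsubsection{The result in more detail}
For a smooth variety $X$ we write
$$\coh^{a,b}(X):=\coh^a(X,\ZZ/p(b))=\coh^{a-b}_{\et}(X,\Omega^b_{X,\log})$$
for syntomic cohomology modulo $p$. These groups are built from the kernel and cokernel of $1-C$ on coherent cohomology, where $C$ is the Cartier operator. The source and target of $1-C$ need not have the same dimension, so $\coh^{a,b}(X)$ can contain a copy of $k$. This happens for $\coh^{2,1}(S)$.

Over an uncountable field, one can hope to show by a countability argument that most classes in such a family are not algebraic. Over $k$ we need an obstruction which applies to each class separately. We take for $Y$ a variety with a $\mu_p$-torsor, of class $y\in\coh^{1,1}(Y)$, and show that a Steenrod operation detects the product $\alpha y$ for every $\alpha\in\coh^{2,1}(S)$ with nonzero Brauer class. The argument works in all higher degrees.

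\begin{theorem}\label{t:higher}
For every $i\geq 3$ there is a smooth projective variety over $k$ whose group $\coh^i_{\nr}(-,\QQ/\ZZ(i-1))$ has infinite $p$-torsion.
\end{theorem}

\noindent This is also contained in Theorem \ref{t:unram}. Over finite fields, infinitude becomes exponential growth.

\begin{theorem}\label{t:introgrowth}
The variety $X$ of Theorem \ref{t:main} has a model $X_0$ over a finite field $\FF_q$ such that, for all $m\geq1$,
$$\big|\coh^3_{\nr}(X_{0,\FF_{q^m}},\QQ/\ZZ(2))[p]\big|\geq p^{-22}q^m .$$
\end{theorem}

\noindent The proof is in Section \ref{su:tower}, where we also obtain a positive $\mu$-invariant along the $\ZZ_p$-extension of $\FF_q$.

Our method says nothing about finiteness of the $\ell$-primary part for $\ell\neq p$. Nor does it reach threefolds, the subject of \cite[Question 5.4]{CTK}; see \cite{SS} for recent vanishing results there.

The closest earlier work is that of Annala and Elmanto \cite{AE}. They construct the syntomic Steenrod operations that we use, found independently by Carmeli and Feng \cite{CF}, and apply them to give a counterexample to the integral crystalline Tate conjecture. Their obstruction, like ours, is the one of Atiyah and Hirzebruch \cite{AH}. What is added here is that it remains injective on a connected unipotent group, and that it computes the whole cokernel in \eqref{e:coker}. The unipotent part of $p$-adic cohomology was studied in connection with cycles by Gros and Suwa \cite{GS1}. The variety $Y$ comes from the construction of Godeaux and Serre \cite{Se}, and Proposition \ref{p:hodge} is a case of the approximation results of Antieau, Bhatt and Mathew \cite{ABM}, for which we include a direct proof. External products with torsion classes also underlie the examples of Benoist and Ottem \cite{BO}. Nonzero unramified classes of order prime to $p$ over $k$ were constructed by Pirutka \cite{Pi}.

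\section{Syntomic cohomology of a product}\label{s:syn}

Varieties are over $k$, except in Section \ref{su:tower}. We omit pull-backs along projections from the notation.

\subsection{The cohomology}

\subsubsection{Logarithmic forms}
Let $X$ be smooth, and let $B^j\subset Z^j\subset\Omega^j$ be the sheaves of exact and of closed forms. On $X_{\et}$ there are exact sequences \cite[Ch.~0, \S2]{Il}
\begin{gather}
0\lra Z^{j-1}\lra\Omega^{j-1}\overset{d}{\lra}B^j\lra0,\label{e:s1}\\
0\lra B^j\lra Z^j\overset{C}{\lra}\Omega^j\lra0,\label{e:s2}\\
0\lra\Omega^j_{\log}\lra Z^j\overset{1-C}{\lra}\Omega^j\lra0.\label{e:s3}
\end{gather}
In weight one, $\coh^{a,1}(X)$ is the flat cohomology group $\coh^a(X,\mu_p)$. We denote by $\beta\colon\coh^{a,b}\to\coh^{a+1,b}$ the Bockstein homomorphism attached to $\ZZ/p^2(b)$.

Suppose that $X$ is also projective. Then
$$\coh^a(X,\ZZ_p(b)):=\varprojlim_m\coh^{a-b}_{\et}(X,W_m\Omega^b_{\log})$$
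has torsion of finite exponent and is finitely generated over $\ZZ_p$ modulo torsion. There is an exact sequence
\begin{equation}\label{e:delta}
\coh^{a-1,b}(X)\overset{\delta}{\lra}\coh^a(X,\ZZ_p(b))\overset{p}{\lra}\coh^a(X,\ZZ_p(b))\lra\coh^{a,b}(X),
\end{equation}
and the reduction of $\delta$ modulo $p$ is $\beta$. See \cite[IV, \S3]{IR} and \cite[\S1]{Mi86}.

\subsubsection{Motivic and unramified classes}
By Geisser and Levine \cite{GL}, the motivic cohomology $\coh^a_M(X,\ZZ/p(b))$ of a smooth variety is $\coh^{a-b}_{\Zar}(X,\Omega^b_{\log})$. It equals $\CH^b(X)/p$ for $a=2b$ and vanishes for $a>2b$. We call a class in $\coh^{a,b}(X)$ \emph{motivic} if it comes from this group. Products of motivic classes are motivic.

Let $\varepsilon\colon X_{\et}\to X_{\Zar}$ be the change of topology. By definition,
$$\coh^{b+1}_{\nr}(X,\ZZ/p(b)):=\coh^0_{\Zar}(X,R^1\varepsilon_*\Omega^b_{\log}).$$
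The Leray spectral sequence of $\varepsilon$ gives the exact sequence
\begin{equation}\label{e:leray}
0\lra\coh^{b+1}_M(X,\ZZ/p(b))\lra\coh^{b+1,b}(X)\lra\coh^{b+1}_{\nr}(X,\ZZ/p(b)).
\end{equation}
The last group embeds in $\coh^{b+1}(k(X),\ZZ/p(b))$ by \cite{GS2}, and this in turn embeds in $\coh^{b+1}(k(X),\QQ/\ZZ(b))$ by the theorem of Bloch, Gabber and Kato \cite[\S2]{BK}. It is therefore a subgroup of $\coh^{b+1}_{\nr}(X,\QQ/\ZZ(b))$. The same holds over finite fields.

\subsubsection{Steenrod operations}
We use the following result of \cite[Theorem 1.1 and \S4]{AE}; see also \cite{CF}.

\begin{mytheorem}\label{t:AE}
For smooth varieties over $k$ there are natural additive operations
$$P^i\colon\coh^{a,b}\lra\coh^{a+2i(p-1),\,b+i(p-1)}\qquad(i\geq0),$$
with $P^0=\mathrm{id}$, having the following properties.
\begin{enumerate}
\item The $P^i$ and $\beta$ send motivic classes to motivic classes.
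\item $P^i(vw)=\sum_jP^j(v)P^{i-j}(w)$, and $\beta$ is a graded derivation.
\item If $y\in\coh^{1,1}$ is motivic, then $P^iy=0$ for $i\geq1$. If $x\in\coh^{2,1}$ is motivic, then $P^1x=x^p$ and $P^ix=0$ for $i\geq2$.
\end{enumerate}
\end{mytheorem}

\noindent Note that (2) takes this form for $p=2$ as well. The additional terms of the motivic Cartan formula are multiples of a class in $\coh^{0,1}=\mu_2(k)$, which is trivial in characteristic $2$.

From these operations we extract the properties of the Milnor operations that we need.

\begin{lemma}\label{l:Q}
There are natural graded derivations $Q_j$ of bidegree $(2p^j-1,p^j-1)$, for $j\geq0$, which preserve motivic classes and satisfy $Q_0=\beta$. If $y\in\coh^{1,1}$ is motivic and $x=\beta y$, then
$$Q_jy=x^{p^j},\qquad Q_jx=0 .$$
\end{lemma}

\begin{proof}
The operator $P_t:=\sum_iP^it^i$ is a ring automorphism of $\coh^{*,*}(X)[[t]]$. Hence $P_t^{-1}\beta P_t=\sum_mD_mt^m$ is a graded derivation, and so is each $D_m$. The operation $D_m$ has bidegree $(2m(p-1)+1,m(p-1))$ and preserves motivic classes. Put $m_j:=(p^j-1)/(p-1)$ and $Q_j:=(-1)^jD_{m_j}$.

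We have $P_ty=y$ and $P_t(x^{p^j})=x^{p^j}+t^{p^j}x^{p^{j+1}}$. Since $m_j+p^j=m_{j+1}$, it follows that
$$P_t^{-1}\beta P_t\,y=P_t^{-1}x=\sum_{j\geq0}(-1)^jt^{m_j}x^{p^j}.$$
Finally $\beta P_tx=\beta(x+tx^p)=0$, because $\beta x=0$.
\end{proof}

\subsubsection{The surface}
Supersingular K3 surfaces exist over $k$ for every $p$. For such a surface $S$ we have $\coh^1(S,\cO)=\coh^0(S,\Omega^1)=0$. We recall the following facts from \cite[\S4]{Ar}, \cite{Mi76} and \cite[II, 7.2]{Il}. The group $\coh^{4,2}(S)\simeq\ZZ/p$ is generated by the class of a point. The group $\Br(S)$ is isomorphic to $k$, so it is killed by $p$, and the Kummer sequence reads
\begin{equation}\label{e:kummer}
0\lra\NS(S)/p\lra\coh^{2,1}(S)\lra\Br(S)\lra0 .
\end{equation}
The middle term is the group of $k$-points of a perfect unipotent group of dimension one, defined over any finite field of definition of $S$.

\begin{lemma}\label{l:K3}
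Let $\alpha\in\coh^{2,1}(S)$.
\begin{enumerate}
\item We have $\beta\alpha=0$ if and only if $\alpha\in\NS(S)/p$.
\item We have $Q_j\alpha=0$ and $Q_j\beta\alpha=0$ for all $j\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Classes of divisors are killed by $\beta$. Conversely, if $\beta\alpha=0$ then $\alpha$ lifts to $\coh^2(S,\mu_{p^2})$. Its Brauer class then lies in $p\Br(S)=0$.

(2) These classes lie in $\coh^{i}_{\et}(S,\Omega^b_{\log})$ with $b=p^j$ and $i>b$. If $b>2$ the sheaf is zero. If $b=2$, then $Z^2=\Omega^2$, and by \eqref{e:s3} the only group to consider is the cokernel of $1-C$ on $\coh^2(S,\Omega^2)\simeq k$. It vanishes because $k$ is algebraically closed.
\end{proof}

\subsection{The auxiliary variety}\label{su:Y}

\subsubsection{The construction}
Fix $n\geq1$. Choose a multiple $N$ of $p$ with $N-N/p\geq n+1$, and integers $w_1,\dots,w_N$ taking each of the values $0,\dots,p-1$ exactly $N/p$ times. Let $\mu_p$ act on $\PP^{N-1}$, with weight $w_i$ on the coordinate $z_i$. The fixed locus $\Sigma$ is a union of $p$ linear spaces of dimension $N/p-1$, and the action is free elsewhere. Thus
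$$U:=(\PP^{N-1}-\Sigma)/\mu_p$$
is a smooth open subset of the projective variety $\PP^{N-1}/\mu_p$.

For a suitable $e>0$, the invariant forms of degree $e$ embed $\PP^{N-1}/\mu_p$ in a projective space. Let $Y=Y_n$ be the zero scheme in $\PP^{N-1}/\mu_p$ of $c:=N-1-n$ general such forms. Since $c>\dim\Sigma$, it is contained in $U$. By Bertini's theorem it is smooth and projective of dimension $n$. Its inverse image $\widetilde Y\subset\PP^{N-1}$ is a complete intersection, which need not be smooth, and $\widetilde Y\to Y$ is a $\mu_p$-torsor.

\subsubsection{The classes $y$, $x$ and $h$}
Let $\GG_m^2$ act on $\AA^N\times\GG_m$, with weight $(1,w_i)$ on $z_i$ and weight $(0,p)$ on the coordinate $u$ of $\GG_m$. Consider the open set where two coordinates $z_i$, $z_j$ with $w_i\neq w_j$ are nonzero. The action on it is free, and the slice $u=1$ shows that the quotient is $U$. Write $\cO(a,b)$ for the line bundle on $U$ whose sections are the functions of weight $(a,b)$. The cotangent sequence of this $\GG_m^2$-torsor descends to an exact sequence
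\begin{equation}\label{e:euler}
0\lra\Omega^1_U\lra\cM\lra\cO^2\lra0,\qquad \cM:=\cO\cdot\dlog u\ \oplus\ \bigoplus_{i=1}^N\cO(-1,-w_i).
\end{equation}

As the weight of $u$ is divisible by $p$, the section $\dlog u$ maps to zero in $\cO^2$. Locally it equals $\dlog(u/s^p)$, where $s$ generates $\cO(0,1)$. It therefore defines a motivic class $y\in\coh^{1,1}(Y)$. We put
$$x:=\beta y=\pm c_1(\cO(0,1)),\qquad h:=c_1(\cO(1,0))\qquad\text{in }\coh^{2,1}(Y).$$
The two basis vectors of $\cO^2$ lift locally to $\dlog s$, for $s$ a generator of $\cO(1,0)$ or of $\cO(0,1)$. Hence the connecting map of \eqref{e:euler} sends them, up to sign, to the Hodge classes of $h$ and $x$.

\subsubsection{Hodge cohomology}
By the \emph{total degree} of $\coh^i(-,\Omega^j)$ we mean $i+j$. A class in $\coh^{a,b}$ has an image in Hodge cohomology, of total degree $a$.

\begin{proposition}\label{p:hodge}
The images of the monomials $y^\epsilon x^ah^b$, with $\epsilon\in\{0,1\}$ and $a,b\geq0$, form a $k$-basis of the Hodge cohomology of $Y$ in each total degree $<n$. They are linearly independent in total degree $n$.
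\end{proposition}

\begin{proof}
The bundle $\cO(a,b)|_Y$ is a direct summand of the direct image of $\cO_{\widetilde Y}(a)$. Since $\widetilde Y$ is a complete intersection of dimension $n$, we get
\begin{equation}\label{e:vanish}
\coh^i(Y,\cO(a,b))=0\qquad\text{for }a<0,\ i<n .
\end{equation}
In the same way $\coh^0(Y,\cO)=k$, and $\coh^i(Y,\cO)=0$ for $0<i<n$.

Put $\cK:=\Omega^1_U|_Y$. The restriction of \eqref{e:euler} to $Y$ gives the Koszul resolution
$$0\to\textstyle\bigwedge^j\cK\to\bigwedge^j\cM\to\bigwedge^{j-1}\cM\otimes\cO^2\to\dots\to\Sym^j(\cO^2)\to0 .$$
As $j$ varies, these form a resolution of $\bigwedge^\bullet\cK$ by a differential graded algebra. The $\cO$-subalgebra generated by $\dlog u$ and $\cO^2$ has zero differential. The quotient by it lies in nonnegative degrees, and its terms are sums of bundles $\cO(a,b)$ with $a<0$. By \eqref{e:vanish}, the monomials of the appropriate bidegree thus form a basis of $\coh^i(Y,\bigwedge^j\cK)$ for $i<n$, and are independent for $i=n$. Twisting the resolution also gives
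\begin{equation}\label{e:vanish2}
\coh^i\big(Y,\textstyle\bigwedge^j\cK\otimes\cO(a,0)\big)=0\qquad\text{for }a<0,\ i<n .
\end{equation}

The conormal bundle of $Y$ in $U$ is $\cN=\cO(-e,0)^{c}$. Writing $D^s$ for the $s$th divided power, we have the exact sequence
$$0\to D^j\cN\to\dots\to\cN\otimes\textstyle\bigwedge^{j-1}\cK\to\bigwedge^j\cK\to\Omega^j_Y\to0 .$$
By \eqref{e:vanish2}, the $j$ terms to the left of $\bigwedge^j\cK$ have no cohomology in degrees $<n$. Hence $\coh^i(Y,\bigwedge^j\cK)\to\coh^i(Y,\Omega^j_Y)$ is bijective for $i<n-j$ and injective for $i=n-j$.
\end{proof}

\subsection{A K\"unneth formula}

Fix $r\geq1$ and put $V:=Y^r$, where $Y=Y_n$. Let $y_i,x_i,h_i$ be the classes coming from the $i$th factor. Let $E$ be the set of formal monomials in these classes which have degree at most one in each $y_i$. Each $v\in E$ defines a class in $\coh^{a(v),b(v)}(V)$. By the K\"unneth formula for Hodge cohomology, Proposition \ref{p:hodge} holds for $V$ and $E$, with the same $n$.

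Fix a point $s_0\in S(k)$. We write $\rcoh$ for the kernel of restriction from $S$ to $s_0$, or from $S\times V$ to $\{s_0\}\times V$. It is a natural direct summand of the cohomology, for each of the sheaves in \eqref{e:s1}--\eqref{e:s3}.

\begin{proposition}\label{p:kunneth}
The product map
$$\bigoplus_{v\in E}\rcoh^{a-a(v),\,b-b(v)}(S)\cdot v\lra\rcoh^{a,b}(S\times V)$$
is bijective for $a<n+2$ and injective for $a=n+2$. Moreover, for $a<n$ the monomials of bidegree $(a,b)$ form an $\FF_p$-basis of $\coh^{a,b}(V)$.
\end{proposition}

\begin{proof}
Let $\cF$ be one of $\Omega$, $Z$, $B$, $\Omega_{\log}$, with $\cF^j=0$ for $j<0$. Multiplication on the right by the monomials gives maps
$$\bigoplus_{v\in E}\rcoh^{\,i-a(v)+b(v)}\big(S,\cF^{j-b(v)}\big)\lra\rcoh^i(S\times V,\cF^j).$$
Call $\cF^j$ \emph{$m$-good} if this map is bijective for $i<m$ and injective for $i=m$.

If $\eta$ is a logarithmic form, then $d(\omega\wedge\eta)=d\omega\wedge\eta$, and $C(\omega\wedge\eta)=C\omega\wedge\eta$ for $\omega$ closed. So the maps above are compatible with the long exact sequences of \eqref{e:s1}, \e qref{e:s2} and \eqref{e:s3}. For any of these sequences, written $0\to\cF'\to\cF\to\cF''\to0$, the five lemma gives three rules:
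\begin{enumerate}
\item[(i)] if $\cF'$ and $\cF$ are $(m+1)$-good, then $\cF''$ is $m$-good;
\item[(ii)] if $\cF'$ and $\cF''$ are $m$-good, then so is $\cF$;
\item[(iii)] if $\cF$ and $\cF''$ are $m$-good, then so is $\cF'$.
\end{enumerate}

The reduced Hodge cohomology of $S$ lies in total degrees $\geq2$. By Proposition \ref{p:hodge} and the K\"unneth formula for coherent cohomology, $\Omega^j$ is therefore $(n+2-j)$-good for every $j$.

We show the same for $B^j$ and $Z^j$ by induction on $j$. We have $B^0=0$. For $j\geq1$, the assertion for $B^j$ follows from that for $Z^{j-1}$, by \eqref{e:s1} and (i). For $j\geq0$, the assertion for $Z^j$ follows from that for $B^j$, by \eqref{e:s2} and (ii). Now \eqref{e:s3} and (iii) show that $\Omega^j_{\log}$ is $(n+2-j)$-good, which is the first claim.

For the second claim, run the same argument with $S$ replaced by a point, $\rcoh$ by $\coh$, and $n+2$ by $n$.
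\end{proof}

\section{The failure of finiteness}

We retain the notation of Section \ref{s:syn}.

\subsection{Unramified classes}

\begin{mytheorem}\label{t:unram}
Let $r\geq1$, let $n=1+2(p+p^2+\dots+p^r)$, and let $V=Y_n^r$. Then $\alpha\mapsto\alpha y_1\cdots y_r$ induces an injection
$$\Br(S)\hookrightarrow\coh^{r+2}_{\nr}(S\times V,\ZZ/p(r+1)).$$
\end{mytheorem}

\begin{proof}
For $\alpha\in\coh^{2,1}(S)$, put $z:=\alpha y_1\cdots y_r\in\coh^{r+2,r+1}(S\times V)$. By \eqref{e:leray} and \eqref{e:kummer}, we must show that $z$ is motivic exactly when $\alpha\in\NS(S)/p$. If $\alpha\in\NS(S)/p$, then $z$ is a product of motivic classes.

For the converse we compute $Q_1\cdots Q_r\beta z$. We have
$$\beta z=\beta\alpha\cdot y_1\cdots y_r+\alpha\cdot\beta(y_1\cdots y_r).$$
By Lemmas \ref{l:Q} and \ref{l:K3}, for $j\geq1$ the derivation $Q_j$ kills $\alpha$, $\beta\alpha$ and every $x_i$, and sends $y_i$ to $x_i^{p^j}$. Each term of $\beta(y_1\cdots y_r)$ contains only $r-1$ of the $y_i$, so $Q_1\cdots Q_r$ kills the second summand. The first summand gives
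\begin{equation}\label{e:key}
Q_1\cdots Q_r\,\beta z=\pm\,\beta\alpha\cdot\det\big(x_i^{p^j}\big)_{1\leq i,j\leq r}.
\end{equation}
This class has bidegree $(2b+1,b)$, where $b=1+p+\dots+p^r$, and $2b+1=n+2$.

Suppose that $z$ is motivic. Then \eqref{e:key} is motivic, hence zero, because motivic cohomology vanishes in that bidegree. The determinant is a signed sum of distinct elements of $E$. So Proposition \ref{p:kunneth} gives $\beta\alpha=0$, and Lemma \ref{l:K3} gives $\alpha\in\NS(S)/p$.
\end{proof}

\noindent Taking $r=1$ yields \eqref{e:inj}, and taking $r=i-2$ yields Theorem \ref{t:higher}.

\subsection{The integral Tate conjecture}

From now on $r=1$, $n=2p+1$ and $X=S\times Y$. Formula \eqref{e:key} becomes
\begin{equation}\label{e:key1}
Q_1\beta(\alpha y)=\pm\,\beta\alpha\cdot x^p .
\end{equation}

\subsubsection{The $p$-adic cycle class map}

\begin{mytheorem}\label{t:coker}
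The map $\alpha\mapsto\delta(\alpha y)$ induces an isomorphism from $\Br(S)$ onto the cokernel of
$$\cl\colon\CH^2(X)\otimes\ZZ_p\lra\coh^4(X,\ZZ_p(2)).$$
\end{mytheorem}

\begin{proof}
Write $T:=\coh^4(X,\ZZ_p(2))$. If $\alpha\in\NS(S)/p$, then $\alpha y$ is motivic. In that case $\delta(\alpha y)$ is the class of its motivic Bockstein, which lies in $\coh^4_M(X,\ZZ(2))=\CH^2(X)$. So the map is well defined.

Suppose that $\delta(\alpha y)$ lies in the image of $\cl$. Then its reduction $\beta(\alpha y)$ is motivic, and $Q_1\beta(\alpha y)=0$ for degree reasons. By \eqref{e:key1}, Proposition \ref{p:kunneth} and Lemma \ref{l:K3}, we have $\alpha\in\NS(S)/p$. So the map is injective.

Let $T'\subset T$ be the subgroup generated by the image of $\cl$ and the classes $\delta(\alpha y)$. It remains to prove that $T'=T$. We have $n\geq5$ and $\coh^{1,0}(S)=0$. By Proposition \ref{p:kunneth}, every $\xi\in\coh^{4,2}(X)$ can therefore be written uniquely as
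\begin{equation}\label{e:expand}
\xi=\pi+\gamma y+\alpha x+\alpha'h+g(x,h).
\end{equation}
Here $\pi\in\coh^{4,2}(S)$, $\gamma\in\coh^{3,1}(S)$, $\alpha,\alpha'\in\coh^{2,1}(S)$, and $g$ is a quadratic form over $\FF_p$. The terms $\pi$ and $g(x,h)$ are classes of cycles, so
$$\beta\xi=\beta\gamma\cdot y+(\beta\alpha-\gamma)\,x+\beta\alpha'\cdot h .$$

Assume now that $\xi$ is the reduction of an element of $T$. Then $\beta\xi=0$, and Proposition \ref{p:kunneth} in degree five gives $\gamma=\beta\alpha$ and $\beta\alpha'=0$. The first equality says that $\gamma y+\alpha x=\beta(\alpha y)$. The second shows, by Lemma \ref{l:K3}, that $\alpha'h$ is the class of a cycle. Hence $\xi$ is the reduction of an element of $T'$, and \eqref{e:delta} gives $T=T'+pT$.

Thus $T/T'$ is $p$-divisible. Since $T$ is finitely generated modulo torsion, Nakayama's lemma shows that $T/T'$ is a quotient of the torsion subgroup of $T$. That subgroup has finite exponent, so $T/T'=0$.
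\end{proof}

\noindent This finishes the proof of Theorem \ref{t:main}. Cycles and the classes $\alpha y$ are defined over finite fields. The equality $T=T'$ thus shows that every element of $T$ is a Tate class, that is, it is fixed by an open subgroup of the Galois group of a field of definition. It also shows that $\cl$ becomes surjective after inverting $p$.

\subsubsection{The other primes}

\begin{proposition}\label{p:ell}
For every prime $\ell\neq p$, the map $\CH^2(X)\otimes\ZZ_\ell\to\coh^4(X,\ZZ_\ell(2))$ is surjective.
\end{proposition}

\begin{proof}
The morphism $\widetilde Y\to Y$ is a universal homeomorphism, and $\widetilde Y$ is a complete intersection of dimension $n\geq5$. By the weak Lefschetz theorem, which does not require $\widetilde Y$ to be smooth, the $\ZZ_\ell$-cohomology of $Y$ in degrees $\leq4$ is free on the powers of $h$. The cohomology of $S$ is torsion-free and lies in even degrees. Moreover $\coh^2(S,\ZZ_\ell(1))=\NS(S)\otimes\ZZ_\ell$, because $\Br(S)$ has no $\ell$-torsion. The claim follows from the K\"unneth formula.
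\end{proof}

\subsection{Growth in the constant field tower}\label{su:tower}

Choose a finite field $\FF_q$ over which $S$ and the equations of $Y$ are defined. Let $S_0$ and $Y_0$ be the resulting models, and put $X_0:=S_0\times Y_0$. The class $y$ is defined on $Y_0$. Let $k_\infty$ be the $\ZZ_p$-extension of $\FF_q$, with Galois group $\Gamma$, and put $\Lambda:=\ZZ_p[[\Gamma]]$. For a field $F$ between $\FF_q$ and $k$, write
$$\mathcal H(F):=\coh^3_{\nr}(X_{0,F},\ZZ/p(2)).$$
The following statement contains Theorem \ref{t:introgrowth}.

\begin{mytheorem}\label{t:growth}
We have $|\mathcal H(\FF_{q^m})|\geq p^{-22}q^m$ for all $m\geq1$. The Pontryagin dual of $\mathcal H(k_\infty)$ has a quotient which is a finitely generated torsion $\Lambda$-module of $\mu$-invariant $[\FF_q:\FF_p]$.
\end{mytheorem}

\begin{proof}
Consider the perfect group over $\FF_q$ whose $k$-points are $\coh^{2,1}(S)$. Its identity component is unipotent of dimension one, hence isomorphic to the perfection of $\GG_a$. So $\coh^{2,1}(S)$ contains $k$ as a $\Gal(k/\FF_q)$-submodule.

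The group $\Gal(k/F)$ has cohomological dimension at most one, and $\coh^{1,1}(S)=0$. The Hochschild--Serre spectral sequence therefore gives
$$\coh^{2,1}(S_{0,F})=\coh^{2,1}(S)^{\Gal(k/F)}\supset F .$$
Multiplication by $y$ now defines a $\Gal(F/\FF_q)$-equivariant map $F\to\mathcal H(F)$. An element of its kernel also maps to zero in $\mathcal H(k)$. By Theorem \ref{t:unram} it lies in $\NS(S)/p$, a group of order $p^{22}$. For $F=\FF_{q^m}$ this proves the first claim.

Take $F=k_\infty$, and let $I\subset\mathcal H(k_\infty)$ be the image of the map. Then $I^\vee$ is a quotient of $\mathcal H(k_\infty)^\vee$, and it is a submodule of finite index in $k_\infty^\vee$. The latter is isomorphic to $\FF_q[[\Gamma]]$; see the proof of \cite[Lemma 2.1.4]{LLTT}. As a $\Lambda$-module it is a sum of $[\FF_q:\FF_p]$ copies of $\Lambda/p\Lambda$, which proves the second claim.
\end{proof}

\end{document}
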